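\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\newcommand{\bphi}{\bar\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\sgc}{sc}

\title{The dynamical critical exponent of the hierarchical $\varphi^4$ model\\ below the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Glauber dynamics of the critical hierarchical $\varphi^4$ model in the regime where the renormalisation group fixed point is not Gaussian, which includes dimension three. For every coupling constant, we prove that the spectral gap in a box of side $L^N$ is $L^{-zN+o(N)}$, with an exponent $z$ that depends only on the fixed point. This exponent takes its free field value at and above the upper critical dimension, and is strictly larger everywhere below it. At distance $\eps$ below the upper critical dimension, the excess is of order $\eps^2$ and we compute its coefficient. The proofs rest on a multiscale analysis of the friction felt by a block spin.
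\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

At a critical point, a local stochastic dynamics is expected to equilibrate a box of side $D$ in time $D^z$. Taking the magnetisation as a test function shows that this time is at least the susceptibility, and the conventional theory of critical slowing down asserts that this bound is sharp. Halperin, Hohenberg and Ma \cite{HHM} predicted that the conventional theory fails below the upper critical dimension. There $z$ should be a new exponent, which exceeds the conventional value by a term of order $\eps^2$ in dimension $4-\eps$; see \cite{HH}.

Polynomial bounds on the critical relaxation time are known for the Ising model in two dimensions \cite{LS}, on trees \cite{DLP}, and in dimensions five and higher \cite{BD}. The mean-field case is solved in \cite{LLP}, and \cite{BBD} surveys the renormalisation group approach. Closest to this paper, Bauerschmidt and Bodineau \cite{BB} found the exponent of the spectral gap for the hierarchical $|\varphi|^4$ model in four dimensions and for hierarchical models in the rough phase. Those models have Gaussian scaling limits, and their exponent is that of the free field. In equilibrium, non-Gaussian fixed points of hierarchical models were constructed for small $\eps$ in \cite{BS,CE,GK,ACG} and in three dimensions in \cite{KW}; see \cite{Slade} for long-range models on $\mathbb Z^d$.

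\medskip

This paper treats the dynamics at the non-Gaussian fixed point. For the one-component hierarchical $\varphi^4$ model, we prove the three parts of the prediction: the exponent $z$ exists, it is anomalous exactly below the upper critical dimension, and the anomaly is asymptotic to an explicit multiple of $\eps^2$. The first two statements involve no small parameter.

The recursion of \cite{BB} loses a factor at each scale that is of first order in the coupling constant. At a non-Gaussian fixed point this loss would change the exponent. We follow instead the \emph{friction} of a block, the least kinetic energy needed to move its conditional law. Flows bound the friction from above, and test functions bound it from below. This pairing is modelled on resistance estimates for fractals \cite{BaBa}, and on variational bounds for transport coefficients as in \cite{LQSY}. Our passage between scales by conditioning on a coarse observation is in the spirit of \cite{GOVW}.

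\medskip

Section~\ref{sec:rec} contains the recursion for the friction, and Section~\ref{sec:rg} the equilibrium input. The existence of $z$ is proved in Section~\ref{sec:exist}, the strict inequality in Section~\ref{sec:anom}, and the expansion in Section~\ref{sec:eps}.

\subsection{Spectral gap}

Let $\mu\propto e^{-H}d\varphi$ be a probability measure on $\R^\Lambda$. Its Glauber (or Langevin) dynamics is $d\varphi=-\nabla H\,dt+\sqrt2\,dB$. The spectral gap is the largest $\gamma$ for which
\[
\gamma\var_\mu(f)\le\mu(|\nabla f|^2)\qquad\text{for all Lipschitz }f .
\]
We call $1/\gamma$ the Poincar\'e constant of $\mu$.

\subsection{Hierarchical covariance}

Fix integers $d\ge1$, $L\ge2$ and a number $0<\alpha<d$. Let $\Lambda_N\subset\mathbb Z^d$ be a cube of side $L^N$. For $0\le j\le N$, partition it into blocks of side $L^j$, called blocks of scale $j$. Let $Q_j$ be the operator that averages over these blocks, and $P_j=Q_{j-1}-Q_j$. We use the covariance
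\[
C_N=\sum_{j=0}^NL^{\alpha j}Q_j .
\]
Its inverse is comparable to the hierarchical fractional Laplacian $\sum_jL^{-\alpha j}P_j+L^{-\alpha N}Q_N$. For $\alpha=2$, it is the hierarchical Green function of \cite{BB} with a mass of order $L^{-N}$, up to an overall factor and the coefficient of $Q_0$. The upper critical dimension is $2\alpha$.

\subsection{Model and results}

For $g>0$ and $\nu\in\R$, let
\[
\mu_N(d\varphi)\propto\exp\Big(-\tfrac12(\varphi,C_N^{-1}\varphi)-\sum_{x\in\Lambda_N}V_0(\varphi_x)\Big)d\varphi,
\qquad V_0(\varphi)=\tfrac14g\varphi^4+\tfrac12\nu\varphi^2 .
\]
Denote its spectral gap by $\gamma_N(g,\nu)$ and its susceptibility by $\chi_N=|\Lambda_N|^{-1}\var(\sum_x\varphi_x)$. The critical point is $\nu_c(g)=\inf\{\nu:\sup_N\chi_N<\infty\}$. We will see that it is finite and that $\chi_N\asymp L^{\alpha N}$ there. The conventional value of $z$ is therefore $\alpha$.

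\begin{theorem}\label{thm:main}
For every $0<\alpha<d$ and $g>0$, there is $z<\infty$ such that
\[
\gamma_N(g,\nu_c(g))=L^{-zN+o(N)}\qquad(N\to\infty).
\]
The exponent depends on $g$ only through the fixed point $V_*$ of Theorem~\ref{thm:rg}, and
\[
z=\alpha\quad\text{if }d\ge2\alpha,\qquad\qquad z>\alpha\quad\text{if }d<2\alpha .
\]
\end{theorem}

In particular, the three-dimensional model with the usual hierarchical Laplacian has $2<z<\infty$ at every coupling.

\begin{theorem}\label{thm:eps}
Let $b=L^d$ and $\alpha=(d+\eps)/2$. As $\eps\downarrow0$, uniformly in $g>0$,
\[
z=\alpha+\frac{2\log L}{81}\bigg(\frac{b-2}{b-1}+9\sum_{m\ge1}\frac1{1+2b^{m/2}}\bigg)\eps^2+o(\eps^2).
\]
\end{theorem}

We do not prove that $V_*$ is independent of $g$. The proofs use the hierarchical structure throughout and give no result on the Euclidean lattice.

\section{Induction on friction coefficients}\label{sec:rec}

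Throughout the paper,
\[
b=L^d,\quad\lambda=L^\alpha,\quad a=\sqrt{\lambda/b}<1,\quad\theta=ba^4=L^{2\alpha-d},\quad c_j=\sum_{k=1}^j\lambda^{-k},\quad c=\frac1{\lambda-1}.
\]
The letter $C$ denotes constants that may change from line to line. For functions on $\R$, we set $\|F\|=\sup_ye^{-|y|}|F(y)|$ and $\|F\|_1=\|F\|+\|F'\|$. The standard inequalities that we use are collected in Appendix~\ref{app:lc}.

\subsection{Hierarchical decomposition}

The blocks form a $b$-ary tree. Write $B^+$ for the parent of $B$, and set $Y_B=aY_{B^+}+\zeta_B$, where the $\zeta_B$ are independent standard normal variables and the root has parent value $0$. The leaves $\varphi_x=Y_{\{x\}}$ have covariance $C_N$.

Now weight this law by $\exp(-\sum_xV_0(\varphi_x))$. Then $\varphi$ has law $\mu_N$, and $Y$ is a Markov chain down the tree. Given a parent value $y$, its children of scale $j$ are independent with law
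\[
T_j(y,dy')\propto e^{-V_j(y')-\frac12(y'-ay)^2}dy',\qquad V_{j+1}=\cR V_j,\qquad\cR V(y)=-b\log\E\,e^{-V(ay+\zeta)} .
\]
For a block $B$ of scale $j$, let $\mu_{j,y}$ be the law of $\varphi|_B$ given $Y_B=y$, and let $\bphi=(ab)^{-j}\sum_{x\in B}\varphi_x$. For $j\ge1$, the Gaussian part of $\mu_{j,y}$ has mean $a^jy$ and inverse covariance
\[
\sA_j=\Big(\sum_{k<j}\lambda^kQ_k\Big)^{-1}=\omega_1^{-1}Q_0-\sum_{i=1}^{j-1}(\omega_i^{-1}-\omega_{i+1}^{-1})Q_i,\qquad\omega_i=\lambda^ic_i .
\]
The off-diagonal entries of $\sA_j$ are nonpositive. Its smallest eigenvalue is $1/\omega_j$, and the constants are eigenvectors for it. Thus $\mu_{j,y}$ is a ferromagnet in a uniform field:
\begin{equation}\label{e:tilt}
\frac{d\mu_{j,y}}{d\mu_{j,0}}=\exp\Big(\frac{y\bphi}{c_j}-\frac{y^2}{2c_j}+V_j(y)-V_j(0)\Big).
\end{equation}
Differentiating \eqref{e:tilt} and the definition of $\cR$ gives
\begin{gather}
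s_j(y):=\mu_{j,y}(\bphi)=y-c_jV_j'(y),\qquad\var_{\mu_{j,y}}(\bphi)=c_js_j'(y),\label{e:s}\\
T_js_j=as_{j+1},\qquad T_jV_j'=\frac{V_{j+1}'}{ab},\qquad V_{j+1}''(y)=\lambda\big(1-\var_{T_j(y,\cdot)}(Y)\big).\label{e:ids}
\end{gather}
These definitions make sense for other initial potentials than $V_0$. In particular, the $K=b^M$ variables of scale $j$ below a variable of scale $j+M$ with value $h$ have the law $\mu_{M,h}$ of the model with initial potential $V_j$. We write $p_h$ for this law.

\begin{lemma}\label{lem:mom}
Assume that the $V_j$ are even, that $V_j''\ge-C$, and that $V_j''\ge0$ outside a bounded interval independent of $j$. Then the measures $T_j(y,\cdot)$ have Poincar\'e constants bounded by some $C_P$. Moreover, there is $\kappa_0>0$ such that, if $Y$ lies $k$ generations below a variable with value $y$,
\begin{equation}\label{e:mom}
\E e^{t|Y|}\le C_te^{ta^k|y|}\quad(t\ge0),\qquad\E e^{\kappa Y^2}\le Ce^{\kappa a^ky^2}\quad(0\le\kappa\le\kappa_0).
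\end{equation}
\end{lemma}

\begin{proof}
Each $V_j$ is an even convex function plus a uniformly bounded one. If the bounded part is dropped, the kernel has Poincar\'e constant at most $1$ and mean at most $a|y|$ in modulus, and it is a $1$-Lipschitz image of a standard normal variable. This gives the first claim and \eqref{e:mom} for $k=1$. The case of general $k$ follows by iteration, using Jensen's inequality $T_j(F^r)\le(T_jF)^r$ for $r\le1$.
\end{proof}

\subsection{Recursion for the friction}

The \emph{friction} at scale $j$ is
\[
R_j(y)=\sup_f\frac{(\partial_y\mu_{j,y}(f))^2}{\mu_{j,y}(|\nabla f|^2)},\qquad\bar R_j=\sup_yR_j(y).
\]
Thus $R_0=1$, and $R_j=\lambda^j$ for the free field. We write $R^V_j$ for the friction of the model with initial potential $V$.

\begin{theorem}\label{thm:rec}
(i) If a vector field $v$ satisfies $\partial_hp_h(F)=p_h(v\cdot\nabla F)$ for all $F$, then
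\begin{equation}\label{e:flow}
R_{j+M}(h)\le p_h\Big(\sum_xR_j(y_x)v_x^2\Big).
\end{equation}
Moreover $R_{j+M}(h)\le\bar R_j\,R_M^{V_j}(h)$.

(ii) If $T_j(y,\cdot)$ has Poincar\'e constant at most $C_P$ for all $y$, then $\bar R_{j+1}\le\lambda C_P^2\bar R_j$. If this holds for all $j$, then $\mu_N$ and $\mu_{N,y}$ have Poincar\'e constants at most $C_P\sum_{j\le N}\bar R_j$.
\end{theorem}

\begin{proof}
Let $f_j$ be the conditional expectation of $f$ given the variables $(y_x)$ of scale $j$. Given these variables, the blocks are independent. By the definition of $R_j$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:grad}
(\partial_xf_j)^2\le R_j(y_x)\,\E\big(|\nabla_xf|^2\,\big|\,y\big),
\end{equation}
where $\nabla_x$ is the gradient in block $x$. Since $\mu_{j+M,h}(f)=p_h(f_j)$, both bounds in (i) follow.

For $M=1$, we have $\partial_hp_h(F)=a\cov(F,\sum_xy_x)$. Hence $R_1^{V_j}\le a^2bC_P^2=\lambda C_P^2$. Finally, $\var f$ is the sum over $j$ of the expected variance of $f_j$ given the variables of scale $j+1$. Each of these conditional laws is a product of measures $T_j(y,\cdot)$, so tensorisation and \eqref{e:grad} give (ii).
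\end{proof}

\section{Renormalisation group flow}\label{sec:rg}

We need the following description of the critical flow at arbitrary coupling. The use of the Lee--Yang theorem for hierarchical flows goes back to \cite{KW,HHW}. The convergence argument adapts the zero number method of Matano \cite{Matano}.

\begin{theorem}\label{thm:rg}
The critical point is finite. For $\nu=\nu_c$, we have $\chi_N\asymp\lambda^N$, and $V_j-V_j(0)$ converges locally uniformly, with all derivatives, to a function $V_*$ such that $\cR V_*-V_*$ is constant. Moreover:

(i) $V_*=0$ if and only if $\theta\le1$.

(ii) If $\theta>1$, then $V_*''(y)\to\lambda-1$ as $|y|\to\infty$, the convergence $V_j''\to V_*''$ is uniform on $\R$, and Lemma~\ref{lem:mom} applies to $(V_j)$ and to $V_*$.
\end{theorem}

\subsection{The critical point}

The measures $\mu_{j,0}$ satisfy the Griffiths and GHS inequalities and the Lee--Yang theorem \cite{SG}. By \eqref{e:s} and GHS, $V_j''$ is nondecreasing on $[0,\infty)$ for $j\ge1$, and it is at most $1/c_j$. It tends to $1/c_j$ at infinity, because $\bphi$ has quartic tails. By \eqref{e:tilt} and the product formula for Lee--Yang measures \cite{Newman}, there are $t_k>0$ such that
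\[
V_j(y)=V_j(0)+\tfrac12V_j''(0)y^2+\sum_k\big(y^2/t_k^2-\log(1+y^2/t_k^2)\big).
\]
In particular $V_j''''(0)=12\sum_kt_k^{-4}>0$. Since $\sum t_k^{-6}\le(\sum t_k^{-4})^{3/2}$, we obtain for $i=0,1,2$
\begin{equation}\label{e:LY}
\Big|\partial^i\Big(V_j(y)-V_j(0)-\tfrac12V_j''(0)y^2-\tfrac1{24}V_j''''(0)y^4\Big)\Big|\le C\,V_j''''(0)^{3/2}|y|^{6-i}.
\end{equation}

\begin{lemma}\label{lem:crit}
The critical point is finite. At $\nu_c$, we have $\lambda^N\le\chi_N\le C\lambda^N$ and $-C\le V_j''(0)\le0$ for $j\ge1$. The constant is independent of $g$ and locally uniform in $\alpha$.
\end{lemma}

\begin{proof}
Let $X_N=\lambda^{-N}\chi_N=\mu_N(\bphi^2)$. Since $\mu_{N+1,0}=\mu_N^{\otimes b}$, \eqref{e:s} gives
\[
X_N=(1+c_N)\big(1-c_{N+1}V_{N+1}''(0)\big).
\]
Let $\mathcal U$ be the set of $\nu$ for which $V_j''(0)>0$ for some $j\ge1$. It is open and contains all large $\nu$. By Griffiths' inequality it is a half-line. For $\nu\in\mathcal U$, \eqref{e:ids} and the Brascamp--Lieb inequality give $0<1/V_{j+1}''(0)\le(1+1/V_j''(0))/\lambda$ from that scale on. As $c_{j+1}=(1+c_j)/\lambda$, it follows that $X_N=O(\lambda^{-N})$. For $\nu\notin\mathcal U$, we have $X_N\ge1$. Hence $\nu_c=\inf\mathcal U$.

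We claim that there is $\bar X>1+c$ such that $X_N>\bar X$ implies $X_{N+1}>X_N$. The measure $\mu_{N+1}$ is $\mu_N^{\otimes b}$ weighted by $\exp(\frac J2(\sum_i\bphi_i)^2)$, where $J$ is bounded below uniformly in $N$. By Griffiths' inequality, $\mu_{N+1}(\bphi_1^2)\ge X_N$ and
\[
\mu_{N+1}(\bphi_1\bphi_2)\ge\frac{\mu_N^{\otimes2}(\tau\sinh J\tau)}{\mu_N^{\otimes2}(\cosh J\tau)},\qquad\tau=|\bphi_1\bphi_2| .
\]
Since $\mu_N(\bphi^4)\le3X_N^2$ \cite{Newman}, the Paley--Zygmund inequality shows that $\tau\ge(1-\eta)X_N$ with probability at least $\eta^4/9$. For large $X_N$, the ratio above is therefore at least $(1-3\eta)X_N$. Thus $X_{N+1}\ge(1-3\eta)a^{-2}X_N$, and the claim follows by taking $\eta$ small.

The set $\{\nu:X_N>\bar X\text{ for some }N\}$ is thus open and disjoint from $\mathcal U$. It contains all very negative $\nu$. So $\nu_c$ is finite and lies in neither set.
\end{proof}

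\subsection{Convergence}

From now on $\nu=\nu_c$.

\begin{lemma}\label{lem:conv}
$V_j-V_j(0)$ converges to a fixed point $V_*$.
\end{lemma}

\begin{proof}
The entire functions $\mu_{j,0}(e^{y\bphi/c_j})$ are bounded by $e^{C|y|^2}$ and are at least $1$ on $\R$. By Montel's theorem, $V_j-V_j(0)$ is precompact, with real analytic limits. The Laplace transform of $T_j(0,\cdot)$ is given by $V_{j+1}$, so these measures are uniformly sub-Gaussian. Hence $\cR$ commutes with subsequential limits, and $V_{j+1}(0)-bV_j(0)$ is bounded. Adding a suitable constant to $V_0$, we may assume that $V_j(0)$ is bounded. Let $f_j=e^{-V_j}$, and let $\mathcal K$ be the set of limit points of $(f_j)$. The map $f\mapsto f^+=(\E f(a\,\cdot+\zeta))^b$ sends $\mathcal K$ onto itself.

Write $\sgc$ for the number of sign changes on $\R$. By Descartes' rule for Laplace transforms \cite[Part~V]{PS}, if $f\ne\tilde f$ and $\sgc(f-\tilde f)<\infty$, then $f^+-\tilde f^+$ has at most $\sgc(f-\tilde f)$ real zeros, counted with multiplicity. It also has the same sign near $+\infty$ as $f-\tilde f$. For even functions, it follows that
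\begin{equation}\label{e:drop}
f^+(0)=\tilde f^+(0)\quad\Longrightarrow\quad\sgc(f^+-\tilde f^+)\le\sgc(f-\tilde f)-2 .
\end{equation}

If $f=f_1$ or $f\in\mathcal K$, then $f\ge C^{-1}e^{-Cy^2}$, so the analytic function $f-f_0$ has finitely many zeros. Therefore $\sgc(f_{j+1}-f_j)$ is finite and nonincreasing, hence eventually constant. From then on, $f_{j+1}(0)-f_j(0)$ has a constant sign. So $f_j(0)$ converges, and all elements of $\mathcal K$ agree at $0$.

The number $\sgc(f^+-f)$ is bounded on $\mathcal K$, and each $f\in\mathcal K$ has an infinite backward orbit in $\mathcal K$. Applying \eqref{e:drop} along this orbit shows that $f^+=f$. Finally, for $f,\tilde f\in\mathcal K$,
\[
\sgc(f-\tilde f)\le\liminf_j\sgc(f-f_j)\le\sgc(f-f_0)<\infty,
\]
and \eqref{e:drop} forces $f=\tilde f$.
\end{proof}

\subsection{The fixed point}

The limit $V_*$ satisfies \eqref{e:LY} and is \emph{admissible}. By this we mean an even analytic fixed point $V$ with $V(0)=0$, $V''(0)\le0$, $V''\le\lambda-1$, and $V''$ nondecreasing on $[0,\infty)$. For such a $V$, let $T$ be its kernel and set
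\[
s(y)=y-cV'(y),\qquad\pi(dy)\propto e^{-(1+1/b)V(y)-\frac12(1-a^2)y^2}dy,\qquad\ell(F)=\frac{\pi(Fs)}{\pi(s^2)} .
\]
The function $s$ is odd and strictly increasing, and $T$ is reversible for $\pi$. As in \eqref{e:ids}, $Ts=as$ and $TV'=V'/(ab)$.

\begin{lemma}\label{lem:fp}
Let $V\ne0$ be admissible. Then $V''(\infty)=\lambda-1$ and $\theta>1$. The function $\Gamma_2=Ts^2-a^2s^2$ is decreasing in $|y|$, and $\pi(s^4)<3\pi(s^2)^2$.
\end{lemma}

\begin{proof}
Integrability of the kernel gives $v:=V''(\infty)>-1$. Letting $y\to\infty$ in \eqref{e:ids} gives $v=\lambda v/(1+v)$, so $v\in\{0,\lambda-1\}$. In particular, $\pi$ has Gaussian tails. The eigenvalues $a$ and $1/(ab)$ differ, so $\pi(V's)=0$. Hence the convex function $V'$ on $(0,\infty)$ is first negative and then positive, and $v=\lambda-1$.

For $t\in[0,1]$, let $W_t(x)=-\log\E e^{-V(x+\sqrt{1-t}\,\zeta)}$. Let $X_t$ solve $dX=-W_t'(X)dt+dB$ with $X_0=ay$. Then $X_t$ has density proportional to $e^{-W_t(x)-(x-ay)^2/2t}$, and $X_1$ has law $T(y,\cdot)$. The process $\E(s(X_1)\mid X_t)$ equals $\hat s_t(X_t)$, where
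\[
\hat s_t(x)=x-(c+1-t)W_t'(x).
\]
The derivative $\hat s_t'$ is nonnegative and not constant. It is decreasing in $|x|$ by the GHS inequality for single-site potentials whose derivative is convex on $[0,\infty)$ \cite{EMN}. It\^o's formula gives $Ts^3=a^3s^3+3as\Gamma_3$, and
\[
\Gamma_2(y)=\int_0^1\E\big[\hat s_t'(X_t)^2\big]dt,\qquad\Gamma_3(y)=\int_0^1\frac{\E[\hat s_t(X_t)\hat s_t'(X_t)^2]}{\E[\hat s_t(X_t)]}dt .
\]
The two integrands are averages of $\hat s_t'^2$ over $x>0$. The weights are $e^{-W_t-x^2/2t}$ times $\cosh(ayx/t)$ and $\hat s_t(x)\sinh(ayx/t)$ respectively. Comparing likelihood ratios, we see that $\Gamma_2$ and $\Gamma_3$ are strictly decreasing in $|y|$, and that $\Gamma_3\le\Gamma_2$.

Pairing the formula for $Ts^3$ with $V'$ gives
\[
\Big(\frac1{ab}-a^3\Big)\pi(V's^3)=3a\,\pi(V's\Gamma_3).
\]
By the sign pattern of $V'$ and $\pi(V's)=0$, we have $\pi(V's^3)>0>\pi(V's\Gamma_3)$. Thus $\theta>1$. Pairing with $s$ instead gives
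\[
(1-a^2)\pi(s^4)=3\pi(s^2\Gamma_3)\le3\pi(s^2\Gamma_2)<3\pi(s^2)\pi(\Gamma_2)=3(1-a^2)\pi(s^2)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rg}]
By Lemma~\ref{lem:fp}, $V_*\ne0$ implies $\theta>1$. Suppose that $V_*=0$, so that $g_j:=V_j''''(0)\to0$ and $V_j''(0)\to0$. The number $g_{j+1}$ is $-\theta$ times the fourth cumulant of $T_j(0,\cdot)$. Expand this measure to first order in $g_j$ about the Gaussian of variance $1/(1+V_j''(0))$. By \eqref{e:LY}, the cumulant is $-g_j(1+o(1))$. So $g_{j+1}/g_j\to\theta$, which forces $\theta\le1$. This proves (i).

For (ii), the functions $V_j''$ are monotone in $|y|$ and bounded above by $1/c_j$, which tends to $\lambda-1=V_*''(\infty)$. Their locally uniform convergence is therefore uniform. The hypothesis of Lemma~\ref{lem:mom} follows.
\end{proof}

\begin{lemma}\label{lem:spec}
For admissible $V$, there is $\kappa>0$ such that for $k\ge1$
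\begin{equation}\label{e:spec}
\|T^kF-\pi(F)-a^k\ell(F)s\|_1\le Ca^ke^{-\kappa k}\|F\| .
\end{equation}
\end{lemma}

\begin{proof}
We have $(TF)'(y)=a\cov_{T(y,\cdot)}(F,Y)$. With \eqref{e:mom}, this gives $|TF|+|(TF)'|\le C\|F\|e^{a|y|}$. So $T$ is compact for $\|\cdot\|$, and it is self-adjoint in $L^2(\pi)$. It suffices to show that an eigenfunction $F$ orthogonal to $1$ and $s$ has eigenvalue $|e|<a$.

Both $(TF)'(y)$ and $\cov_\pi(F,s)$ are integrals of $F'$ against strictly positive densities. In particular $F'$ changes sign. If $\tilde F'=|F'|$, it follows that
\[
|e|\cov_\pi(\tilde F,s)<\cov_\pi(T\tilde F,s)=a\cov_\pi(\tilde F,s).\qedhere
\]
\end{proof}

\section{Existence of the exponent}\label{sec:exist}

In this section and the next, $\theta>1$. The symbols $T,s,\pi,\ell$ refer to $V_*$, and $R^*=R^{V_*}$. By Theorem~\ref{thm:rec}, the sequence $\bar R^*_M$ is finite and submultiplicative. We define $z$ by
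\begin{equation}\label{e:z}
L^z=\lim_{M\to\infty}(\bar R^*_M)^{1/M}=\inf_M(\bar R^*_M)^{1/M}.
\end{equation}
The test function $\bphi$ gives $R^*_M(0)\ge\lambda^M$, so $z\ge\alpha$. We show that $z$ is the exponent of $\gamma_N$. We will use that $T_j\to T$ in the operator norm of $\|\cdot\|$, which follows from Theorem~\ref{thm:rg} and \eqref{e:mom}.

\subsection{Lower bound on the gap}

\begin{lemma}\label{lem:large}
There is $h_1$ such that $R_{j+1}(h)\le\bar R_j$ for $|h|\ge h_1$ and $j$ large. The same holds for $R^*$, for all $j$.
\end{lemma}

\begin{proof}
Let $U'(y)=V_j'(y)+y-ah$, so that $\cov_{p_h}(F,U'(y_x))=p_h(\partial_xF)$ when $M=1$. Write $y=U'(y)/\lambda+r(y)$, where $r'=(\lambda-1-V_j'')/\lambda$. Then
\[
R_1^{V_j}(h)\le\lambda\big(\lambda^{-1}+C_P\|r'\|_{L^2(T_j(h,\cdot))}\big)^2 .
\]
By Theorem~\ref{thm:rg}(ii), the norm tends to $0$ as $|h|,j\to\infty$. So the right-hand side is eventually less than $1$.
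\end{proof}

\begin{proposition}\label{prop:lowergap}
$\gamma_N\ge L^{-zN-o(N)}$.
\end{proposition}

\begin{proof}
Fix $M$, and let $\Sigma=(ab)^{-M}c_M^{-1}\sum_xy_x$, so that $\partial_hp_h(F)=\cov(F,\Sigma)$. For a smooth compactly supported vector field $v$, let $\delta v=-p_h^{-1}\operatorname{div}(p_hv)$. Integration by parts and Theorem~\ref{thm:rec}(ii) give
\[
R_M^{V_j}(h)^{1/2}\le\|v\|_{L^2(p_h)}+C_M\var_{p_h}(\Sigma-\delta v)^{1/2}.
\]
The right-hand side is continuous as $(V_j,h_j)\to(V_*,h)$. Its infimum over $v$ at $(V_*,h)$ is $R_M^*(h)^{1/2}$, since $C_c^\infty$ is a core for the generator. Hence $R_M^{V_j}(h)\le2\bar R^*_M$ for $|h|\le h_1$ and large $j$. By Theorem~\ref{thm:rec}(i) and Lemma~\ref{lem:large},
\[
\bar R_{j+M}\le\max(\bar R_{j+M-1},\,2\bar R^*_M\bar R_j).
\]
So $\limsup_j\bar R_j^{1/j}\le(2\bar R^*_M)^{1/M}$. Let $M\to\infty$ and apply Theorem~\ref{thm:rec}(ii).
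\end{proof}

\subsection{Upper bound on the gap}

We first find a good test function on $M$ scales of the fixed point model. We then use it repeatedly in the original model.

\begin{lemma}\label{lem:F}
For $\eta>0$, there are arbitrarily large $M$, with $|h_0|\le h_1$ and a function $F$ of $K=b^M$ variables, such that in the fixed point model
\[
|F|\le1,\qquad|\nabla F|\le C,\qquad p_{h_0}(|\nabla F|^2)\le L^{-zM},\qquad\ell\big(h\mapsto p_h(F)\big)\ge2e^{-3\eta M}.
\]
\end{lemma}

\begin{proof}
There are infinitely many $M$ with $\bar R^*_M>\bar R^*_{M-1}$. For these, Lemma~\ref{lem:large} and \eqref{e:z} give $|h_0|\le h_1$ with $R:=R^*_M(h_0)\ge\frac12L^{zM}$. The variance of $\Sigma$ under $p_h$ is $1/c_M-V_*''(h)$. It is bounded in $h$ and $M$, so $\Sigma$ is uniformly sub-Gaussian about its mean.

Let $\mathsf P_t$ be the Glauber semigroup of $p_{h_0}$, and let $F_0=R^{-1}\int_0^\infty\mathsf P_t(\Sigma-p_{h_0}\Sigma)\,dt$. This function is increasing and centred, with $\cov(F_0,\Sigma)=1$ and $p_{h_0}(|\nabla F_0|^2)=1/R$. By Theorem~\ref{thm:rec}(ii), its variance is at most $e^{o(M)}$. Let $F_1$ be its truncation at $\pm e^{\eta M}$. By the H\"older and Chebyshev inequalities, $\cov(F_1,\Sigma)=1-o(1)$.

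Set $F=e^{-\eta M}\mathsf P_1F_1$. It is increasing and satisfies the first three bounds. Since $\|\mathsf P_1F_1-F_1\|_2^2\le1/R$, we also have $\cov(F,\Sigma)\ge\frac12e^{-\eta M}$. The function $m(h)=p_h(F)$ is increasing by the FKG inequality, and $m'(h_0)\ge\frac12e^{-\eta M}$ while $|m''|\le C$. So $m$ rises by at least $C^{-1}e^{-2\eta M}$ on $[h_0,h_0+1]$. Because $s$ is strictly increasing, $\cov_\pi(m,s)\ge C^{-1}e^{-2\eta M}$.
\end{proof}

Fix $\eta,M,h_0,F$ as in the lemma. A \emph{slow coordinate} of scale $j$ and cost $D$ is a Lipschitz function $u$ of the field in a block of scale $j$ such that, with $m(y)=\mu_{j,y}(u)$,
\[
|u|\le1,\qquad\ell(m)\ge e^{-3\eta M},\qquad\mu_{j,y}(|\nabla u|^2)\le De^{\eta y^2}\quad(y\in\R).
\]

\begin{proposition}\label{prop:glue}
There are $C_1,C$ with the following property. Let $\eta$ be small, $M$ large depending on $\eta$, and $j$ large depending on $M$. Put $M'=\lceil C_1\eta M\rceil$. If there is a slow coordinate of scale $j$ and cost $D$, then there is one of scale $j+M'+M$ and cost $DL^{-zM}e^{C\eta M}$.
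\end{proposition}

The proof is given in Section~\ref{sec:glue}. We first draw the consequence.

\begin{proposition}\label{prop:uppergap}
$\gamma_N\le L^{-zN+o(N)}$.
\end{proposition}

\begin{proof}
For large $M$ and $j$, the function $\tanh\bphi$ is a slow coordinate. Indeed, its mean $m$ is increasing, with $m'(0)\ge C^{-1}$ and $|m''|\le C$. Iterate Proposition~\ref{prop:glue} up to a scale within $M+M'$ of $N$, and use the resulting $u$, in one block $B$, as a test function.

By \eqref{e:mom}, $\mu_N(|\nabla u|^2)$ is at most a constant times the cost. The density of $Y_B$ is bounded below on compact sets. Since $|m|\le1$ and $\ell(m)\ge e^{-3\eta M}$, the variance of $m(Y_B)$, and hence of $u$, is bounded below independently of $N$. Therefore
\[
\limsup_N\frac{\log\gamma_N}N\le-\frac{M(z\log L-C\eta)}{M+M'} .
\]
Let $M\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:glue}}\label{sec:glue}

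We would like to evaluate $F$ on copies of $u$, but these do not have the law for which $F$ was chosen. We treat them instead as observations of the variables $Y$, and average $F$ over the posterior law. In exponents of the form $C\eta M$, the constant does not depend on $\eta$.

\medskip\noindent\emph{Step 1: averaging.}
In a block of scale $j'=j+M'$, with sub-blocks $i$ of scale $j$, let
\[
w=\frac1{\ell(m)(ab)^{M'}}\sum_i\big(u_i-\pi(m)\big).
\]
Then $w-\bphi=(ab)^{-M'}\sum_ie_i$, where $e_i=(u_i-\pi(m))/\ell(m)-\bphi_i$. Let $\bar e_k$ be the conditional mean of $e_i$ as a function of its ancestor of scale $j+k$. Thus $\bar e_0=(m-\pi(m))/\ell(m)-s_j$. Since $s_j\to s$ and $T_j\to T$, \eqref{e:spec} gives, for large $j$,
\[
\|\bar e_k\|\le Ce^{3\eta M}a^ke^{-\kappa k}\qquad(k\le M').
\]
By \eqref{e:s}, $\bphi_i$ is uniformly sub-Gaussian about its mean given $Y_i$.

Decompose $\sum_ie_i$ into martingale increments, one for each scale. The increment at scale $j+k$ is $b^k$ times a sum of $b^{M'-k}$ conditionally independent centred terms. By the Marcinkiewicz--Zygmund inequality and \eqref{e:mom}, for every $q<\infty$,
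\begin{equation}\label{e:w}
\|w-\bphi\|_{L^q(\mu_{j',0})}\le C_qe^{3\eta M}\sum_{k=0}^{M'}\lambda^{-(M'-k)/2}e^{-\kappa k}\le C_qe^{-\eta M},
\end{equation}
if $C_1$ is large. Increasing $C_1$, we also ensure that changing the field in one sub-block changes $w$ by at most $e^{-2\eta M}$. Note that $|w|\le e^{C\eta M}$.

\medskip\noindent\emph{Step 2: convexity of the posterior.}
Consider a block of scale $j'+M$, with sub-blocks $x$ of scale $j'$. Let $Z_x=w_x+e^{-\eta M}\xi_x$, with independent standard normal $\xi_x$. Write $\E_h$ for the joint expectation when the top variable equals $h$. Let $k(y,r)$ be the density of $Z_x$ given $Y_x=y$, and let $\langle\cdot\rangle_{y,r}$ be the expectation given $Y_x=y$ and $Z_x=r$. By \eqref{e:tilt}, the function $\Psi_r(y)=V_{j'}(y)-\log k(y,r)$ satisfies
\begin{equation}\label{e:Psi}
\Psi_r''(y)=\frac1{c_{j'}}-\frac{\var_{y,r}(\bphi)}{c_{j'}^2},\qquad\partial_r\Psi_r(y)=e^{2\eta M}\big(r-\langle w\rangle_{y,r}\big).
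\end{equation}

Put $\omega=z\log L+2\log b+1$. By \eqref{e:mom}, we can fix $k_1$ such that $|Y_x|>k_1\sqrt M$ has probability at most $e^{-\omega M}$ under $\E_{h_0}$. Call $r$ \emph{good} if $\var_{y,r}(\bphi)\le c_{j'}/2$ for all $|y|\le k_1\sqrt M$. We claim that $Z_x$ is good under $\E_{h_0}$ except with probability $2e^{-\omega M}$.

For $|y|\le k_1\sqrt M$, the density \eqref{e:tilt} has $L^2$ norm $e^{O(M)}$. So it suffices to show that under $\mu_{j',0}$ the exceptional probability is $O(e^{-\omega'M})$ for any given $\omega'$. By \eqref{e:w}, we can choose $k_2$ such that $|Z|>k_2\sqrt M$ has probability $O(e^{-\omega'M})$. Let
\[
\Xi=(\bphi-Z)^2\exp\big(k_1\sqrt M|\bphi-Z|/c_{j'}\big)\mathbf 1_{|Z|\le k_2\sqrt M}.
\]
If $|\bphi-Z|\le M^{-1/2}$, then $\Xi\le C(\bphi-Z)^2$. By \eqref{e:w}, the complementary event has probability smaller than any exponential in $M$. Also $\|\Xi\|_{2q}\le e^{C_qM}$, because $\bphi$ is sub-Gaussian. Hence $\|\Xi\|_q\le C_qe^{-\eta M}$ for every $q$. By Markov's inequality, $\langle\Xi\rangle_{0,Z}\le1/M$ except with probability $O(e^{-\omega'M})$.

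If $|r|\le k_2\sqrt M$ and $\langle\Xi\rangle_{0,r}\le1/M$, then Jensen's inequality gives, for $|y|\le k_1\sqrt M$,
\[
\langle(\bphi-r)^2\rangle_{y,r}\le\frac{\langle\Xi\rangle_{0,r}}{\langle e^{y(\bphi-r)/c_{j'}}\rangle_{0,r}}\le\frac{e^{k_1/c_{j'}}}M .
\]
So $r$ is good, and the claim follows.

\medskip\noindent\emph{Step 3: the new coordinate.}
Let $\mathcal Q=\{\max_x|Y_x|\le k_1\sqrt M\}$, and define
\[
G(r)=\E_{h_0}\big(F(Y)\,\big|\,Z=r,\ \mathcal Q\big),\qquad U(\varphi)=\E_\xi\,G(Z).
\]
Clearly $|U|\le1$. The derivative $\partial_xG$ is the posterior covariance of $F$ with $-\partial_r\Psi_{r_x}(Y_x)$. By \eqref{e:Psi}, $|\nabla G|^2\le Ke^{C\eta M}$ everywhere.

Suppose that all $r_x$ are good. Then the posterior is supported on the cube $\mathcal Q$, and its potential has Hessian at least $1/(2c)$. Moreover $|\partial_y\partial_r\Psi|\le e^{C\eta M}$ on the cube. The Poincar\'e inequality, applied to both factors of the covariance, gives
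\[
|\nabla G(r)|^2\le e^{C\eta M}\,\E_{h_0}\big(|\nabla F|^2\,\big|\,Z=r,\ \mathcal Q\big).
\]
It also bounds the posterior variance of $F$ by $2c$ times the last expectation. For large $j$ we have $\E_{h_0}|\nabla F(Y)|^2\le2L^{-zM}$. By Step 2 and the choice of $\omega$, we conclude that
\begin{equation}\label{e:G}
\E_{h_0}|\nabla G(Z)|^2\le L^{-zM}e^{C\eta M},\qquad\E_{h_0}\big(G(Z)-F(Y)\big)^2\le CL^{-zM}.
\end{equation}

\medskip\noindent\emph{Step 4: other values of $h$.}
The density of $\E_h$ with respect to $\E_0$ is $e^{h\Sigma-\psi(h)}$, where $\psi\ge0$ and $\psi''=1/c_M-V''_{j'+M}$. By Theorem~\ref{thm:rg}(ii), $\psi(h)\le\eta^3h^2+C_\eta$ for large $M$ and $j$. So the density of $\E_h$ with respect to $\E_{h_0}$ has $L^{1/\eta}$ norm at most $C_\eta e^{\eta h^2/4}$. H\"older's inequality, \eqref{e:G} and the uniform bound on $\nabla G$ give
\begin{equation}\label{e:Gh}
\E_h|\nabla G(Z)|^2\le L^{-zM}e^{C\eta M}e^{\eta h^2/4},\qquad\E_h|G(Z)-F(Y)|\le C_\eta L^{-zM/2}e^{\eta h^2/4}.
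\end{equation}
By the second bound and Lemma~\ref{lem:F}, $\ell(h\mapsto\E_hU)\ge e^{-3\eta M}$ for large $j$.

\medskip\noindent\emph{Step 5: the cost.}
By the chain rule and Jensen's inequality,
\[
\E_h|\nabla U|^2\le e^{6\eta M}\sum_xb^{-M'}\sum_{i\subset x}\E_h\big[|\nabla u_i|^2\,\partial_xG(Z)^2\big].
\]
Let $Z'$ be obtained by resampling the field in block $i$ given $Y_i$. This shifts the mean of $Z_x$ by at most $e^{-2\eta M}$, which is the variance of the noise. On $\{|\xi_x|\le e^{\eta M}\}$, the two Gaussian densities therefore have a bounded ratio. Given the variables of scale $j$, the vector $Z'$ is independent of $\nabla u_i$ and has the law of $Z$. Hence
\[
\E_h\big[|\nabla u_i|^2\,\partial_xG(Z)^2\big]\le CD\,\E_h\big[e^{\eta Y_i^2}\big(\partial_xG(Z)^2+e^{-M^2}\big)\big].
\]
Bound $Y_i^2$ by its maximum over the $b^{M+M'}$ blocks of scale $j$, and sum over $x$. By \eqref{e:mom}, $e^{\eta\max_iY_i^2}$ has $L^{\kappa_0/\eta}$ norm at most $e^{C\eta M}e^{\eta h^2/4}$. H\"older's inequality, \eqref{e:Gh} and the uniform bound on $\nabla G$ then give
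\[
\E_h|\nabla U|^2\le DL^{-zM}e^{C\eta M}e^{\eta h^2}.\tag*{\qed}
\]

\section{The exponent is anomalous}\label{sec:anom}

By \eqref{e:z}, we can now work in the fixed point model. We build test functions by adding a small cubic correction every $M$ scales. The correction is affine in each variable, so that only means and variances have to be followed.

\subsection{Induction on test functions}

For a function $u$ of the field in a block, let $m(y)$ be its mean given the top value $y$. We say that an odd polynomial $u$ satisfies $\mathsf H(D)$, with parameters $A$ and $\delta$, if
\begin{gather*}
m=s+\rho,\quad\ell(\rho)=0,\quad\|\rho\|_1\le A\delta,\qquad\|\var(u\mid\cdot)\|\le A,\\
\E(|\nabla u|^2\mid\cdot)=D(1+\Delta),\quad\pi(\Delta)=0,\quad\|\Delta\|\le A\delta .
\end{gather*}
For large $A$, the function $\bphi$ satisfies $\mathsf H(\lambda^{-j})$ at all large scales $j$, since its mean is $s+c\lambda^{-j}V_*'$. If $\mathsf H(D)$ holds at scale $j$ and $A\delta$ is small, then
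\begin{equation}\label{e:RD}
R^*_j(0)\ge\frac{m'(0)^2}{D(1+\Delta(0))}\ge\frac1{2D}.
\end{equation}

Let $\cP$ be an odd polynomial of degree three in $K=b^M$ variables, affine in each of them. Below, $m(y)$ and $s(y)$ also denote the vectors $(m(y_x))_x$ and $(s(y_x))_x$, and $\E$ is the expectation when the top variable $h$ has law $\pi$. Set
\[
\hat G_m(h)=(ab)^{-M}p_h\big(\cP(m(y))\big).
\]

\begin{lemma}\label{lem:step}
Let $M$ be large, and let $A_0\ge1$ bound $\|\hat G_s\|_1$ and $\|h\mapsto p_h(\partial_x\cP(s(y)))\|$ for all $x$. Let $A=CA_0$, and let $\delta$ be small. If $u$ satisfies $\mathsf H(D)$ at scale $j$, then some function satisfies $\mathsf H(D_+)$ at scale $j+M$, where
\begin{equation}\label{e:D}
\frac{\lambda^MD_+}D=\frac{K^{-1}\sum_x\E\big[(1+\Delta(y_x))(1-\delta\,\partial_x\cP(u))^2\big]}{(1-\delta\,\ell(\hat G_m))^2}.
\end{equation}
The constant $C$ and the threshold for $M$ depend only on bounds on $V_*''$ and on the constants in \eqref{e:mom} and \eqref{e:spec}. The threshold for $\delta$ depends in addition on $M$ and the size of the coefficients of $\cP$. The estimate \eqref{e:spec} is used only for $k=M$.
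\end{lemma}

\begin{proof}
Let $\tilde U=(ab)^{-M}(\sum_xu_x-\delta\cP(u))$. Given $(y_x)$, the $u_x$ are independent, and $\partial_x\cP(u)$ does not involve $u_x$. Therefore
\begin{align*}
\E(\tilde U\mid h)&=s+a^{-M}T^M\rho-\delta\hat G_m,\\
\E(|\nabla\tilde U|^2\mid h)&=\frac D{\lambda^MK}\sum_x\E\big[(1+\Delta(y_x))(1-\delta\,\partial_x\cP(u))^2\,\big|\,h\big].
\end{align*}
We take $U=\tilde U/(1-\delta\ell(\hat G_m))$. Its mean has $\ell$-value $1$, and \eqref{e:D} follows by integrating over $h$.

Every remainder below is a sum of products of at most six factors of size $O(e^{|y_x|})$. By \eqref{e:mom}, its expectation and the $h$-derivative of that expectation are $O(e^{|h|})$ once $6a^M\le1$. Thus \eqref{e:spec} gives
\[
\|\rho_+\|_1+\|\Delta_+\|\le C(e^{-\kappa M}A+A_0)\delta+O(\delta^2).
\]
The conditional variance of $(ab)^{-M}\sum_xs(y_x)$ is bounded uniformly in $M$, since its martingale increments have variances $O(\lambda^{-k})$. Hence $\|\var(U\mid\cdot)\|\le C\lambda^{-M}A+C+O(\delta)$. The hypothesis is reproduced.
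\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose first that $\theta\le1$. Then $\inf V_j''=V_j''(0)\to0$, and each $V_j$ is convex outside a compact set. So $T_j(y,\cdot)$ has Poincar\'e constant at most $1+o(1)$ as $j\to\infty$, and a bounded one for each fixed $j$. Theorem~\ref{thm:rec} gives $\gamma_N\ge\lambda^{-N-o(N)}$. Conversely $\gamma_N\le1/\chi_N\le\lambda^{-N}$. Thus $z=\alpha$.

Now let $\theta>1$. By Propositions~\ref{prop:lowergap} and~\ref{prop:uppergap}, the exponent exists and is given by \eqref{e:z}. It remains to prove that $z>\alpha$.

Fix $M$ large, and take $\cP(u)=u_{x_1}u_{x_2}u_{x_3}$. Here $x_1$ and $x_2$ lie below different children of the same child of the top block, and $x_3$ lies below another child of the top block. With $q=a^{-2}Ts^2=s^2+a^{-2}\Gamma_2$, we have
\[
\hat G_s=\frac{a^{2M}}K\,sq,\qquad\sum_x\E\,\partial_x\cP(s(y))=a^{2M}\big(\pi(q)+2\pi(s^2)\big).
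\]
Expanding \eqref{e:D} to first order in $\delta$ gives
\[
\frac{\lambda^MD_+}D=1-\frac{2\delta a^{2M}}{K\pi(s^2)}\Big(3\pi(s^2)^2-\pi(s^4)-a^{-2}\cov_\pi(s^2,\Gamma_2)\Big)+O(\delta^2),
\]
uniformly over all $u$ that satisfy $\mathsf H(D)$. The bracket is strictly positive by Lemma~\ref{lem:fp}. For small $\delta>0$, the ratio is therefore at most a fixed number smaller than $1$. Iterating and using \eqref{e:RD}, we obtain $L^z>\lambda$.\qed

\section{The $\eps$-expansion}\label{sec:eps}

We fix $b$ and let $\eps\downarrow0$, so that $\lambda\to\sqrt b$ and $\theta=L^\eps$. We first fix $M$ large and then take $\eps$ small. Constants $C$ and $O(\cdot)$ are independent of $M$ unless indexed by it. All are independent of $g$.

\subsection{Expansion of the fixed point}

Let $\sigma^2=1/(1-a^2)$, and let $H(y)=\frac14(y^4-6\sigma^2y^2+3\sigma^4)$.

\begin{lemma}\label{lem:g}
There is $g_*=(1+o(1))\frac{\sqrt b-1}{9(\sqrt b+1)}\,\eps\log L$ such that $V_*-g_*H$, up to a constant, and its first two derivatives are $O(g_*^{3/2}(1+|y|)^6)$.
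\end{lemma}

\begin{proof}
By Lemma~\ref{lem:crit}, the fixed points form a precompact family. As in the proof of Lemma~\ref{lem:conv}, every limit as $\eps\to0$ is an admissible fixed point with $\theta=1$. Such a limit vanishes by Lemma~\ref{lem:fp}. So $V_*\to0$.

Expand $V_*$ in the Hermite polynomials of variance $\sigma^2$. By \eqref{e:LY}, it equals a constant plus $\nu_*(y^2-\sigma^2)+g_*H$ plus a remainder of the stated size, where $g_*>0$. The Gaussian kernel $\mathcal G F(y)=\E F(ay+\zeta)$ multiplies the Hermite polynomial of degree $k$ by $a^k$. Taylor's formula gives
\[
\cR V_*=b\,\mathcal GV_*-\tfrac b2\big(\mathcal G(V_*^2)-(\mathcal GV_*)^2\big)+O\big((|\nu_*|+g_*)^3\big),
\]
with an error of polynomial growth in $y$. The component of degree two gives $\nu_*=O(g_*^2)$. The component of degree four of $H^2$ is $18\sigma^4H$. Therefore
\[
g_*=\theta g_*-9\theta\sigma^4(1-a^4)g_*^2+O(g_*^{5/2}),
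\]
and the claim follows since $a^2\to b^{-1/2}$.
\end{proof}

In particular, $V_*''\ge-Cg_*$, and \eqref{e:mom} holds uniformly in $\eps$. Let $p_h^0$ be the Gaussian law on $\R^K$ with mean $a^Mh$ and covariance $\sA_M^{-1}$. For small $\eps$, the measures obtained from $p_h^0$ with potentials $tV_*$, $t\in[0,1]$, are uniformly log-concave. Differentiating in $t$, we see that replacing $p_h$ by $p_h^0$ in the expectations below costs $O_M(g_*)$, times a factor in $h$. This factor is polynomial for polynomial integrands, and at most $e^{|h|}$ for the products considered in Lemma~\ref{lem:step}.

Let $\cL$ and $\cL_0$ be the Helffer--Sj\"ostrand operators of $p_h$ and $p_h^0$. Define the polynomial vector field $w=\cL_0^{-1}(H''(y_x))_x$, and the number
\[
S=\Big(\frac{\sqrt b+1}{\sqrt b-1}\Big)^2\bigg(\frac{b-2}{3(b-1)}+3\sum_{m\ge1}\frac1{1+2b^{m/2}}\bigg).
\]
The following Gaussian computation is carried out in Appendix~\ref{app:gauss}.

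\begin{lemma}\label{lem:gauss}
There are a polynomial $\cP$ as in Section~\ref{sec:anom} and centred random variables $X_x$ such that, under $p_h^0$:

(i) $\E X_x^2=6SM+O(1)$, $\;\|w_x-\E w_x-X_x\|_2\le C|h|$, and $|\E w_x|\le C(1+h^2)$.

(ii) $(ab)^{-M}\E\cP(y)$ and $\E\,\partial_x\cP(y)$ are bounded multiples of $h^3$ and $h^2$ respectively.

(iii) If the variables $\eta_x$ are independent and centred given $y$, with variances at most $Ae^{|y_x|}$, then $\|\partial_x\cP(y+\eta)-X_x\|_2\le C_Ae^{|h|}$.
\end{lemma}

\subsection{Upper bound on the exponent}

Let $v=\omega_M^{-1}\cL^{-1}\mathbf 1$. By the Helffer--Sj\"ostrand representation, $a^Mv$ is a vector field as in Theorem~\ref{thm:rec}(i), and $|v|\le C_M$. Since $\cL\mathbf 1=\omega_M^{-1}\mathbf 1+(V_*''(y_x))_x$, Lemma~\ref{lem:g} shows that $\cL(v-\mathbf 1+g_*w)$ is $O_M(g_*^{3/2})$ times a polynomial in $y$ and $h$. Therefore
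\[
\|v-\mathbf 1+g_*w\|_{L^4(p_h)}\le C_Mg_*^{3/2}(1+|h|)^C .
\]
Differentiating $p_h(s(y_x))=a^Ms(h)$ gives the exact identity $p_h(s'(y_x)v_x)=s'(h)$. So only the variance of $s'(y_x)v_x$ adds to the friction. To leading order, this variance is $g_*^2\var(w_x+cH''(y_x))$. By Lemma~\ref{lem:gauss}(i),
\[
p_h\big(s'(y_x)^2v_x^2\big)\le s'(h)^2+g_*^2\big(6SM+C_2\sqrt M(1+h^2)\big)+C_Mg_*^{5/2}(1+|h|)^C .
\]
Consider the weight
\[
W(y)=s'(y)^2+2C_2\sqrt M\,g_*^2y^2+\iota g_*^2e^{|y|}.
\]
We have $p_h(y_x^2v_x^2)\le\sigma^2+a^{2M}h^2+C_Mg_*(1+|h|)^C$ and $p_h(e^{|y_x|}v_x^2)\le C_M+\frac12e^{|h|}$. Choose $\iota=\iota(M)>0$ small, and then $\eps$ small. Then for all $h$,
\[
p_h\big(W(y_x)v_x^2\big)\le W(h)+g_*^2(6SM+C\sqrt M).
\]
Also $\inf W\ge1-o(1)$ as $\eps\to0$. Indeed, $s'=1-o(1)$ for $|y|\le3\log g_*^{-1}$, and the last term of $W$ exceeds $1$ elsewhere. By \eqref{e:flow},
\[
R^*_j\le rW\quad\Longrightarrow\quad R^*_{j+M}\le r\lambda^M\big(1+g_*^2(6SM+C\sqrt M)\big)W .
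\]
The hypothesis holds with some finite $r$ for each $j<M$. Iteration bounds $R_j^*$ on $[-h_1,h_1]$, and Lemma~\ref{lem:large} then bounds $\bar R_j^*$. We conclude that
\begin{equation}\label{e:up}
L^{zM}\le\lambda^M\big(1+g_*^2(6SM+C\sqrt M)\big).
\end{equation}

\subsection{Lower bound on the exponent}

We apply Lemma~\ref{lem:step} with $\delta=g_*$ and the polynomial of Lemma~\ref{lem:gauss}. As $\eps\to0$, the kernel $T$ converges in operator norm to the Gaussian kernel at $\eps=0$, to which Lemma~\ref{lem:spec} applies. So \eqref{e:spec} holds for $k=M$ with uniform constants once $\eps$ is small. By Lemma~\ref{lem:gauss}(ii), we can take $A_0$, and hence $A$, independent of $M$. For the same reason,
\[
\bar x:=K^{-1}\sum_x\E\,\partial_x\cP(u)=O(1).
\]

The second moment of $\partial_x\cP(u)$ depends only on the conditional means and variances of the inputs, and $m(y)=y+O(g_*e^{|y|})$. By parts (i) and (iii) of Lemma~\ref{lem:gauss}, it equals $6SM+O(\sqrt M)$. Since $\pi(\Delta)=0$ and $\|\Delta\|=O(g_*)$, the numerator in \eqref{e:D} is
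\begin{equation}\label{e:num}
1-2g_*\bar x+g_*^2\big(6SM+O(\sqrt M)\big).
\end{equation}

For the denominator, integration by parts and Lemma~\ref{lem:g} give $|\ell(F)-\pi(F')|\le Cg_*\|F\|$. So $\ell(\hat G_m)=\pi(\hat G_m')+O(g_*)$. Shifting all variables by $a^Mh$ before differentiating, we find
\[
\hat G_m'(h)=\frac1K\sum_xp_h\big(\partial_x\cP(m(y))\,m'(y_x)\big)-\frac1K\cov_{p_h}\Big(\cP(m(y)),\sum_xV_*'(y_x)\Big).
\]
Since $\|m'-1\|=O(g_*)$, the first term has $\pi$-mean $\bar x+O(g_*\sqrt M)$. By the Helffer--Sj\"ostrand representation for $p_h^0$, the second term is $-g_*K^{-1}\sum_xp_h^0(w_x\,\partial_x\cP)$, up to an error $O_M(g_*^{3/2})$. By Lemma~\ref{lem:gauss}, its $\pi$-mean is $-g_*(6SM+O(\sqrt M))$. The denominator in \eqref{e:D} is therefore
\begin{equation}\label{e:den}
1-2g_*\bar x+g_*^2\big(12SM+O(\sqrt M)\big).
\end{equation}
The first-order terms in \eqref{e:num} and \eqref{e:den} cancel in the ratio. Iterating and using \eqref{e:RD}, we obtain
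\begin{equation}\label{e:low}
L^{zM}\ge\lambda^M\big(1+g_*^2(6SM-C\sqrt M)\big).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:eps}}

By \eqref{e:up} and \eqref{e:low}, for each large $M$ and all small $\eps$,
\[
(z-\alpha)\log L=g_*^2\big(6S+O(M^{-1/2})\big).
\]
Let $\eps\to0$ and then $M\to\infty$, and insert the value of $g_*$ from Lemma~\ref{lem:g}.\qed

\appendix

\section{Standard estimates for Gibbs measures}\label{app:lc}

Let $\mu\propto e^{-U}$ on $\R^k$, with Glauber semigroup $\mathsf P_t$. The constants below do not depend on $k$. General references are \cite{BGL,BL,HS}.

\begin{enumerate}
\item If $\operatorname{Hess}U\ge\kappa>0$, then $\mu$ and its restrictions to convex sets have Poincar\'e constant at most $1/\kappa$. For $k=1$, the measure $\mu$ is a $\kappa^{-1/2}$-Lipschitz image of the standard normal law. Adding a bounded function $W$ to $U$ multiplies the Poincar\'e constant by at most $e^{\operatorname{osc}W}$.
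\item If $\operatorname{Hess}U\ge\kappa>0$, let $\cL=-\Delta+\nabla U\cdot\nabla+\operatorname{Hess}U$, acting on vector fields. Then $\cov_\mu(F,G)=\mu(\nabla F\cdot\cL^{-1}\nabla G)$. Since $|e^{-t\cL}v|\le e^{-\kappa t}\mathsf P_t|v|$, the norm of $\cL^{-1}$ on $L^p(\mu)$ is at most $1/\kappa$ for $1\le p\le\infty$.
\item If $\operatorname{Hess}U\ge-C$, then $\|\nabla\mathsf P_1F\|_\infty\le C'\|F\|_\infty$.
\item If the off-diagonal entries of $\operatorname{Hess}U$ are nonpositive, then $\mathsf P_t$ preserves increasing functions, and increasing functions are positively correlated.
\end{enumerate}

\section{Proof of Lemma~\ref{lem:gauss}}\label{app:gauss}

Write $\sA=\sA_M$, $\sC=\sA^{-1}$ and $y=\xi+a^Mh$, where $\xi$ is centred with covariance $\sC$. We take $\eps$ so small that $\theta^{2M}\le1+1/M$. The kernel $e^{-t\sA}$ is nonnegative, with row sums $e^{-t/\omega_M}$. Define
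\[
p(x_1,x_2,x_3)=\int_0^\infty\sum_x\prod_{l=1}^3e^{-t\sA}(x,x_l)\,dt\ge0,\qquad X_x=3\sum_{x_1,x_2}p(x,x_1,x_2):\!\xi_{x_1}\xi_{x_2}\!:,
\]
where Wick products are taken with respect to $\sC$. Then $X$ is the gradient of the solution of the Poisson equation with right-hand side $\sum_x:\!\xi_x^3\!:$, for the Gaussian dynamics. Let $p'$ be the restriction of $p$ to triples of distinct sites, and set
\[
\cP(y)=\sum_{x_1,x_2,x_3}p'(x_1,x_2,x_3):\!y_{x_1}y_{x_2}y_{x_3}\!:.
\]
This polynomial is odd and affine in each variable.

\medskip\noindent\emph{Proof of (i).}
Redefine $P_M=Q_{M-1}$, so that $\sC=\sum_{i=1}^M\omega_iP_i$. Let $m_{ijk}=\sum_xP_i(0,x)P_j(0,x)P_k(0,x)$. Wick's rule gives
\[
\E X_x^2=6\int_0^\infty\sum_{x'}(\sC e^{-t\sA})(x,x')^3\,dt=6\sum_{i,j,k}m_{ijk}\frac{\omega_i\omega_j\omega_k}{\omega_i^{-1}+\omega_j^{-1}+\omega_k^{-1}} .
\]
The number $m_{ijk}$ vanishes unless the two smallest indices agree. For $i<k<M$,
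\[
m_{iik}=(b-1)^2b^{-i-k},\qquad m_{iii}=(b-1)(b-2)b^{-2i},
\]
and $m_{iiM}=O(b^{-i-M})$. Now $\omega_i=(\lambda^i-1)/(\lambda-1)$ and $\lambda^2=\theta b$. The terms with smallest index $i$ therefore sum to
\[
\frac1{(\sqrt b-1)^4}\bigg(\frac{(b-1)(b-2)}3+3(b-1)^2\sum_{m\ge1}\frac1{1+2b^{m/2}}\bigg)=S,
\]
up to an error $O(\lambda^{-i}+\lambda^{i-M}+1/M)$. Hence $\E X_x^2=6SM+O(1)$.

Next, $H''(y_x)=3:\!\xi_x^2\!:+\,6a^Mh\xi_x+3a^{2M}(h^2-\sigma^2)$, so
\[
w_x=X_x+3a^Mh(\sC\xi)_x+3a^{2M}\omega_M(h^2-\sigma^2).
\]
The rest of (i) follows from
\begin{equation}\label{e:top}
a^{2M}\omega_M=O(1),\qquad a^{2M}\sC^3(x,x)=O(1).
\end{equation}

\medskip\noindent\emph{Proof of (ii).}
We have $\E\cP(y)=a^{3M}h^3\sum p'$ and $\E\,\partial_x\cP(y)=3a^{2M}h^2\sum_{x_1,x_2}p'(x,x_1,x_2)$. Since $\sum_{x_1,x_2}p(x,x_1,x_2)=\omega_M/3$, the claim follows from \eqref{e:top}.

\medskip\noindent\emph{Proof of (iii).}
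The definition of $p$ gives
\begin{equation}\label{e:p}
\sum_{x_2}p(x,x_1,x_2)\le\tfrac12\sC(x,x_1),\qquad\sum_{x_1}p(x,x_1,x_1)\le\tfrac12\sC(x,x)\le\tfrac12\sigma^2 .
\end{equation}
So the triples with a repeated site contribute $O(1)$ to $X_x$ in $L^2$, that is, $\|\partial_x\cP(\xi)-X_x\|_2\le C$. The entries of $\sC$ are nonnegative, so \eqref{e:top} and \eqref{e:p} give $\|\partial_x\cP(y)-\partial_x\cP(\xi)\|_2\le C(|h|+h^2)$.

Finally,
\[
\partial_x\cP(y+\eta)-\partial_x\cP(y)=6\sum_{x_1}\eta_{x_1}\sum_{x_2}p'(x,x_1,x_2)y_{x_2}+3\sum_{x_1,x_2}p'(x,x_1,x_2)\eta_{x_1}\eta_{x_2}.
\]
By conditional independence, the Cauchy--Schwarz inequality and $\sC\ge1$, its second moment is at most $C_Ae^{|h|}$ times
\[
a^{2M}h^2\sC^2(x,x)+\sum_{i,j,k}m_{ijk}\frac{\omega_k}{(\omega_i^{-1}+\omega_j^{-1}+\omega_k^{-1})^2}.
\]
The first term is $O(h^2)$, because $\sC^2(x,x)=O(M)$. In the sum, a term whose largest index is $k$ is $O(\lambda^{-k})$, and there are $O(k)$ nonzero such terms. So the sum is bounded.\qed

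\end{document}
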